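# Tracy–Widom universality for last passage percolation beyond the exponent 3/7

Claude

*Autonomous unpublished manuscript*

**Abstract.** Han, Xu and Zhou [*Bernoulli* **24** (2018) 1787–1833] studied extreme eigenvalues by restricting a supremum to a net, comparing the resulting maximum with a tractable one, and invoking anti-concentration. We use loosely analogous steps for directed last passage percolation in an $n\times k$ rectangle. There the discretization error can exceed the fluctuations, and we prove that it acts as a deterministic shift. Two results follow for every nondegenerate weight distribution with all moments finite. (i) The passage time has Tracy–Widom fluctuations when $k\to\infty$ and $k\le n^{\alpha}$ for some $\alpha<3/5$. This passes the exponent $3/7$ obtained in 2005. (ii) Its law of large numbers has an explicit, non-universal term of order $k$, valid for every $\alpha<1$.

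## 1 Introduction

Directed last passage percolation is a basic model of random growth and of queues in series. Given independent and identically distributed (i.i.d.) weights $w_j(s)$, the passage time is
$$L(n,k)=\max_{1=s_0\le s_1\le\dots\le s_k=n}\ \sum_{j=1}^k\ \sum_{s=s_{j-1}}^{s_j}w_j(s).\tag{1.1}$$
A central conjecture says that, for light-tailed weights, $L(n,k)$ fluctuates like the largest eigenvalue of a matrix from the Gaussian unitary ensemble (GUE), that is, according to the law $F_2$ of Tracy and Widom (1994).

When $k$ is proportional to $n$, Johansson (2000) proved this for exponential and geometric weights by means of exact formulas. Johansson (2001) and Gravner, Tracy and Widom (2001) solved a variant with Bernoulli weights.

For general weights, the known results concern thin rectangles. Glynn and Whitt (1991) found a Brownian limit for fixed $k$. Baryshnikov (2001) and Gravner, Tracy and Widom (2001) identified that limit with the largest GUE eigenvalue. Martin (2004) showed that the first correction to the limit shape near the axis is universal. Baik and Suidan (2005) obtained the Tracy–Widom limit for $k\le n^{\alpha}$, $\alpha<3/14$, under four moments. Bodineau and Martin (2005) obtained it for $\alpha<\frac67(\frac12-\frac1q)$ under $q$ moments, hence for $\alpha<3/7$ when all moments are finite. Suidan (2006) gave a proof by Lindeberg's method in a smaller range. As far as we know, $3/7$ is the best exponent available for general weights.

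This exponent has a simple origin. A Gaussian approximation loses at least a constant at each of the $k-1$ turns of a path. The fluctuations have size $n^{1/2}k^{-1/6}$, and the two quantities meet at $k=n^{3/7}$.

Our argument loosely resembles the method of Han, Xu and Zhou (2018). They write a sparse eigenvalue as a supremum and restrict it to a net. They then apply the comparison inequality of Chernozhukov, Chetverikov and Kato (2014) and conclude by anti-concentration. We work with a net of turning times and with comparison and anti-concentration bounds adapted to paths. In their problem the error made in passing to the net is negligible. In ours it is not, and the main work is to show that it acts as a constant per turn, up to a remainder of order roughly $(k/n)^{1/2}$.

This has two consequences. First, the Tracy–Widom law holds for all $\alpha<3/5$, once the centering is corrected by an explicit multiple of $k$. Second, the correction depends on the whole weight distribution. Hence no comparison with the Gaussian vector of the same covariance can pass $3/7$ in general. This applies also to the recent sharp bounds of Chernozhukov, Chetverikov, Kato and Koike (2026) and Lopes and Masini (2026).

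### 1.1 Notation

Limits are taken as $n\to\infty$, with $k=k_n$, and inequalities are asserted for large $n$. The letters $c,C$ denote positive constants that do not depend on $n$ and may change between occurrences. Intervals of times are intervals of integers unless stated otherwise. We write $\Rightarrow$ for convergence in distribution, and $\wedge,\vee$ for coordinatewise minimum and maximum.

### 1.2 Structure of the paper

Section 2 states the comparison theorem and explains its proof. Section 3 applies it to fluctuations, and Section 4 to the law of large numbers. Section 5 records what remains open. All proofs are in Section 6.

## 2 Main results

We work under two assumptions.

**Assumption 2.1.** The weights are i.i.d. with a fixed law that has finite moments of all orders. We denote its mean by $\mu$, its variance by $\sigma^2>0$, its third central moment by $\kappa$, and its characteristic function by $\varphi$.

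**Assumption 2.2.** For some fixed $\alpha<1$, we have $n^{2/5}\le k\le n^{\alpha}$.

No density is required, and the weights may be lattice valued or negative. Define
$$\mathfrak c=\frac{\kappa}{2\sigma^2}+\frac1\pi\int_0^\infty\log\left(\frac{1-|\varphi(t)|^2}{\sigma^2t^2}\right)\frac{dt}{t^2}.\tag{2.1}$$
The integral converges absolutely by Lemma 6.6.

We compare $L(n,k)$ with a solvable model of the same skewness. Let $p\in(0,1)$ be the unique solution of $(1-2p)/\sqrt{p(1-p)}=\kappa/\sigma^3$. For i.i.d. Bernoulli($p$) variables $b_j(s)$, put
$$\mathcal L(n,k)=\max_{0=s_0\le\dots\le s_k=n}\sum_{j=1}^k\sum_{s_{j-1}<s\le s_j}b_j(s),\qquad L^{\rm B}(n,k)=\frac{\mathcal L(n,k)-p(n-k)}{\sqrt{p(1-p)}}.$$

**Theorem 2.1.** *Let Assumptions 2.1 and 2.2 hold. Suppose that, for some fixed $\gamma>0$,*
$$\lambda_n\ge n^{\gamma}\big(k^{3/2}n^{-1/2}+n^{1/2}k^{-1/2}\big).\tag{2.2}$$
*Put $\tilde L=\{L(n,k)-\mu(n+k)-\mathfrak ck\}/\sigma$. Then, for every bounded function $\phi$ with two bounded derivatives,*
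$$\sup_{b\in\mathbb R}\left|\mathbb E\,\phi\Big(\frac{\tilde L-b}{\lambda_n}\Big)-\mathbb E\,\phi\Big(\frac{L^{\rm B}(n,k)-b}{\lambda_n}\Big)\right|\to0 .$$

For small $\gamma$, the scale in (2.2) is smaller by a power of $n$ than the scale $k$ reached by strong approximation. The first term of (2.1) comes from skewness. The second is the constant in Siegmund's (1979) corrected diffusion approximation for the maximum of a random walk, here the difference of two rows. See also Asmussen, Glynn and Pitman (1995). The theorem says that each turn of the optimal path contributes this constant.

We sketch the proof. First, turning times are restricted to a net of mesh $n^{\varepsilon}$. What a path could gain between net points becomes a random reward attached to each turn.

Next, we show that a reward at one turn acts as a constant. To see this, we insert independent ladder excursions into the environment at the point where the optimal path turns. The operation nearly preserves the law of the environment. The surroundings of the turn are therefore nearly independent of the passage time. The insertion can fail when a competing path is almost optimal, and an anti-concentration bound controls this possibility.

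Finally, we compare the two models on the net. Gaussian smoothing removes lattice effects. A dyadic coupling that uses three matching moments then turns the replacement of a row into two rewards.

Several ingredients are borrowed. Ladder excursions were used to describe a walk seen from its extremum by Tanaka (1989) and Bertoin (1993). The dyadic construction is that of Komlós, Major and Tusnády (1976). Our anti-concentration argument uses a monotone resampling similar to that of Bates and Chatterjee (2020).

## 3 Application I: Tracy–Widom fluctuations

The fluctuations of $\mathcal L(n,k)$ are classical when $k\asymp n$. We need them in thin rectangles, and prove the following version by the usual steepest descent.

**Lemma 3.1.** *If $k\to\infty$ and $k=o(n)$, then $\{L^{\rm B}(n,k)-2\sqrt{nk}\}/(n^{1/2}k^{-1/6})\Rightarrow F_2$.*

**Theorem 3.1.** *Let Assumption 2.1 hold. If $k\to\infty$ and $k\le n^{\alpha}$ for some $\alpha<3/5$, then*
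$$\frac{L(n,k)-\mu(n+k)-2\sigma\sqrt{nk}-\mathfrak c\,k}{\sigma\,n^{1/2}k^{-1/6}}\ \Rightarrow\ F_2 .$$

**Remark 3.1.** Suppose that $k/n^{3/7}\to y<\infty$ and that the term $\mathfrak ck$ is omitted. Then the limit is $F_2$ shifted by $\mathfrak c\,y^{7/6}/\sigma$. So $3/7$ is the exact threshold for the uncorrected centering whenever $\mathfrak c\ne0$. Since $1-|\varphi(t)|^2<\sigma^2t^2$ for $t>0$, we have $\mathfrak c<0$ for every law with $\kappa\le0$.

**Remark 3.2.** Applying Theorem 3.1 to the weights $-w_j(s)$ gives the corresponding result for directed first passage percolation.

## 4 Application II: a second-order law of large numbers

For nonnegative weights, $L(n,k)$ is the time at which customer $n$ leaves the last of $k$ queues in series, when all customers are initially waiting at the first. The next theorem refines the approximation $\mu n+2\sigma\sqrt{nk}$ to this time.

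**Theorem 4.1.** *Let Assumption 2.1 hold. If $k/n^{3/7}\to\infty$ and $k\le n^{\alpha}$ for some $\alpha<1$, then*
$$\frac{L(n,k)-\mu(n+k)-2\sigma\sqrt{nk}}{k}\to\mathfrak c\quad\text{in probability.}$$

Some values of (2.1) are listed below.

| Weight law | $\mathfrak c$ |
|---|---|
| exponential or geometric | $0$ |
| standard Gaussian | $\zeta(1/2)/\sqrt\pi\approx-0.824$ |
| uniform on $\{-1,1\}$ | $-1$ |
| Bernoulli($p$) | $-p$ |

The first line is a check on the formula. For standard exponential weights, the two terms of (2.1) are $1$ and $-\pi^{-1}\int_0^\infty t^{-2}\log(1+t^2)\,dt=-1$. This agrees with the known centering $(\sqrt n+\sqrt k)^2$.

## 5 Discussion

We have not proved the universality conjecture for $k\asymp n$, and our fluctuation result stops at the exponent $3/5$. At that point the remainder $k^{3/2}n^{-1/2}$ in (2.2) reaches the size of the fluctuations. We expect the centering to contain a further non-universal term of this order, but we do not prove it. Such a term should involve interactions between consecutive turns, which our argument only bounds.

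## 6 Proofs

Replacing $w$ by $(w-\mu)/\sigma$, we assume $\mu=0$ and $\sigma=1$. Fix a small $\varepsilon>0$ and put $B=n^{\varepsilon}$. In an expression $B^C$ the exponent is an absolute constant. Other constants may depend on $\varepsilon$ and on the weight law. An event is *rare* if its probability is $O(n^{-10})$.

### 6.1 Proof of the main results

#### 6.1.1 Models with rewards

Let $k\ge2$, $m\ge B^{20}$ and $N$ be integers with $km\le N\le 2km$ and $km\le2n$. A *model* consists of the following data.

- Independent random vectors $\omega_j(t)$, $1\le j\le k$, $t\ge1$, called *cells*, whose laws depend only on the row $j$. Thus the columns $(\omega_j(t))_{j\le k}$ are i.i.d.
- *Increments* $X_j(t)=x_j(\omega_j(t))$, with mean $0$ and variance $1$.
- *Rewards* $\tau_j(t)=r_j(\omega_j(t),\omega_{j+1}(t))$ for $j<k$.
- A *horizon* $T$, uniform on $[N,N+m)$ and independent of the cells.

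We require each moment of the increments and rewards to be bounded uniformly in $j$ and $n$. The estimates below depend on the model only through these bounds.

Put $S_j(t)=\sum_{s\le t}X_j(s)$ and $Z_j=S_j-S_{j+1}$. A *path* is a sequence $\pi=(t_j)$ with $1=t_0\le t_1\le\dots\le t_k=T$. Its *turns* are $t_1,\dots,t_{k-1}$, and its *segment* in row $j$ is $(t_{j-1},t_j]$. Define
$$H(\pi)=\sum_{j=1}^k\{S_j(t_j)-S_j(t_{j-1})\}+\sum_{j=1}^{k-1}\tau_j(t_j),\qquad G=\max_\pi H(\pi).$$
The *deficit* of $\pi$ is $G-H(\pi)$. Since
$$H(\pi\wedge\pi')+H(\pi\vee\pi')=H(\pi)+H(\pi'),\tag{6.1}$$
there is a smallest maximizer $\pi^*=(t_j^*)$.

Let $S[(s,a)\to(t,b)]$ be the largest sum of increments, without rewards, over paths from time $s$ in row $a$ to time $t$ in row $b$. Let $\Omega_0$ be the event that, for all $s\le t\le T$ and $a\le b$, with $\ell=b-a+1$,
$$|\tau_a(t)|\le B,\qquad |S_a(t)-S_a(s)|\le B\sqrt{t-s},$$
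$$\Big|S[(s,a)\to(t,b)]-2\sqrt{(t-s)\ell}\Big|\le B(\sqrt{t-s}+\ell).$$
Its complement is rare by Lemma 6.10. The first lemma says that nearly optimal paths are nowhere steep.

**Lemma 6.1.** *There is a constant $C_0$ such that the following holds on $\Omega_0$, for any horizon in $[km,3km]$. If a path has deficit at most $x$ and $r\ge C_0(B^2+x/\sqrt m)$, then $t_{j+r}-t_j\ge m$ for all $0\le j\le k-r$.*

Let $D_j$ be the smallest deficit of a path whose segment in row $j$ is disjoint from that of $\pi^*$. In particular, $D_j=0$ if $t^*_{j-1}=t^*_j$. Put
$$\beta_j=m^{-1/2}+\sup_{x\ge1}\,\mathbb P(D_j\le x)/x .$$

**Lemma 6.2** (Anti-concentration). *If $k^2\ge m$, then $\sum_j\beta_j\le B^Ck/\sqrt m$. If $k=2$ and $\tau_1=0$, then $\beta_1+\beta_2\le B^C/\sqrt m$.*

We also need rewards that depend weakly on distant columns. Let $T_2$ be an independent variable, uniform on $[2m,3m)$. Let $\Lambda$ be the power of two in $[8n,16n)$. Let $V$ be uniform on $[0,\Lambda)$ and independent of the cells, $T$ and $T_2$.

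A random function $e$ on $[1,6n]$, independent of $T$ and $T_2$ jointly with the cells and $V$, is *quasi-local at turn $i$* if $\mathbb Ee(t)^2\le Cn$ and the following holds. For each power of two $M\le n$ there is a function of the form
$$e_M(t)=g_M\Big((\omega_i(s),\omega_{i+1}(s))_{t-M<s\le t+M},\ t+V\bmod M\Big),\qquad t\ge M,$$
such that, outside a rare event and for all $t$ and $M$,
$$|e(t)|\le B,\qquad |e(t)-e_M(t)|\le BM^{-1/2}.\tag{6.2}$$
An ordinary reward $\tau_i$ is quasi-local, with $e_M=e$. Define
$$\theta_i[e]=\mathbb E\max_{1\le t\le T_2}\{Z_i(t)+e(t)\},\qquad \bar G=G-\sum_{j<k}\theta_j[\tau_j].$$
Let $\mathcal F$ be the class of functions $f$ with $|f'|\le1$ and $|f''|\le m^{-1/2}$. This class is translation invariant.

**Lemma 6.3** (A reward acts as a constant). *Consider a model with $\tau_i=0$, and let $e$ be quasi-local at turn $i$. Put $G[e]=\max_\pi\{H(\pi)+e(t_i)\}$. Then, for all $f\in\mathcal F$,*
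$$\big|\mathbb Ef(G[e]-\theta_i[e])-\mathbb Ef(G-\theta_i[0])\big|\le B^C(\beta_i+\beta_{i+1}).$$

#### 6.1.2 Proof of Theorem 2.1

The proof has three steps. We pass to a net, compare the two models on the net, and identify the shift.

Choose $q\ge3$ with $B^{-(q-1)/2}\le n^{-3}$, and put $h_0=q+1$. Let $h\in[B,2B]$ be a multiple of $h_0$. Set $N=\lceil n/h\rceil$ and $m=\lfloor N/k\rfloor$, so that $hm\sim n/k$ and $k^2\ge m$. We take $\varepsilon$ so small that $m\ge B^{20}$ and, for the finitely many exponents $C$ that occur,
$$B^C\sqrt h\,\big(k/\sqrt m+\sqrt m\big)=o(\lambda_n).\tag{6.3}$$

Write $U\approx U'$ if $\mathbb E\phi((U-b)/\lambda_n)-\mathbb E\phi((U'-b)/\lambda_n)\to0$ uniformly in $b$. This holds if $U-U'=o_{\mathbb P}(\lambda_n)$. Also, a fixed multiple of $y\mapsto\lambda_nh^{-1/2}\phi((\sqrt hy-b)/\lambda_n)$ belongs to $\mathcal F$. Hence
$$\sup_{f\in\mathcal F}|\mathbb Ef(U)-\mathbb Ef(U')|\le B^Ck/\sqrt m\quad\Longrightarrow\quad\sqrt h\,U\approx\sqrt h\,U'.\tag{6.4}$$

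**Step I.** We treat both passage times at once. For standardized weights and $\iota\in\{0,1\}$, put $P_j(s)=\sum_{r\le s}w_j(r)$ and
$$\Gamma_j(s)=P_j(s)-P_{j+1}(s)+\iota w_{j+1}(s),\qquad L^\iota(n)=P_k(n)+\max_{1\le s_1\le\dots\le s_{k-1}\le n}\sum_{j<k}\Gamma_j(s_j).$$
Then $L^1(n)=L(n,k)$. For the weights $d(b_j(s)-p)$, where $d=\{p(1-p)\}^{-1/2}$, we have
$$L^0(n)=L^{\rm B}(n,k)-pdk+O(1).\tag{6.5}$$

Note that $n\le hT<n+hm$. Apply Lemma 6.1 to the increments $w_j$ and rewards $\iota w_{j+1}$, with $hm$ in place of $m$ and with horizon $hT$. Outside a rare event, the optimal path has at most $CB^2$ turns after time $n$. Moving these turns to time $n$ bounds $L^\iota(hT)-L^\iota(n)$ from above. Extending a path along the last row bounds it from below. Thus $|L^\iota(hT)-L^\iota(n)|\le B^C\sqrt{hm}$.

Now let the cell $\omega_j(t)$ consist of the weights $w_j(s)$ with $s\in I_t=(h(t-1),ht]$. Set
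$$S_j(t)=h^{-1/2}P_j(ht),\qquad\tau_j(t)=h^{-1/2}\max_{s\in I_t}\Gamma_j(s)-Z_j(t).$$
This is a model, by the inequalities of Doob and Rosenthal. Dropping the order constraints inside each $I_t$ shows that $L^\iota(hT)\le\sqrt hG+P_1(h)$.

Conversely, start from $\pi^*$. If $t_j^*$ differs from all other turns, let $s_j$ maximize $\Gamma_j$ on $I_{t_j^*}$. Otherwise put $s_j=ht_j^*$. Outside a rare event, this loses at most $4B\sqrt h\,\#\{j:D_j=0\}$. The expected number of such $j$ is at most $\sum_j\beta_j$. By Lemma 6.2 and (6.3),
$$L^\iota(n)-(k-1)\mathsf M\approx\sqrt h\,\bar G,\qquad \mathsf M:=\mathbb E\max_{1\le s\le hT_2}\Gamma_1(s).\tag{6.6}$$

**Step II.** We show that $\sqrt h\,\bar G$ is the same, in the sense of $\approx$, for the two weight laws.

*Removing rewards.* Take any model, and let $\bar G_0$ refer to the model with the same increments and zero rewards. Switch on the rewards one at a time, in uniformly random order. When $r$ rewards are still off, the next one is uniform among them. By Lemmas 6.2 and 6.3, this step changes $\mathbb Ef(\bar G)$ by at most $r^{-1}B^Ck/\sqrt m$ on average. Summing over $r$ and using (6.4) gives
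$$\sqrt h\,\bar G\approx\sqrt h\,\bar G_0.\tag{6.7}$$

*Smoothing the increments.* A normalized sum of $r$ variables means their sum divided by $\sqrt r$.

**Lemma 6.4.** *There are $\varsigma>0$ and a variable $\tilde w$ with the following properties. It is the sum of a finitely supported variable and an independent $N(0,\varsigma^2)$ variable. Its first $q$ moments are those of a normalized sum of $h_0$ weights.*

*Let $S$ and $\tilde S$ be walks whose steps are normalized sums of $h$ weights and of $h/h_0$ copies of $\tilde w$, respectively. Let $\xi(t)$ be independent $N(0,\varsigma^2)$ variables. Then the total variation distance between $(S(t)+\xi(t))_{t\le\ell}$ and $(\tilde S(t)+\xi(t))_{t\le\ell}$ is at most $C\ell n^{-3}$.*

Add such a variable $\xi_j(t)$ to each cell, and use the rewards $\tau_j=\xi_j-\xi_{j+1}$. Then $G+\xi_k(T)-\xi_1(1)$ is a function of $T$ and the processes $S_j+\xi_j$. Replacing every $S_j$ by $\tilde S_j$ changes its law by $O(1/n)$ in total variation. By the Cauchy–Schwarz inequality, each $\theta_j[\tau_j]$ changes by $O(mn^{-3/2})$, so their sum changes by $o(1)$.

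We apply (6.7) before and after this replacement. It remains to compare two models with zero rewards and smoothed increments. Denote their increments by $X$ and $Y$. The two variables $\tilde w$ have the same first three moments, by the choice of $p$.

*Replacing the rows.*

**Lemma 6.5.** *An $X$-row and a $Y$-row can be coupled so that $Y(t)-X(t)=e(t)-e(t-1)$ for $1\le t\le6n$. Here $\mathbb Ee(t)=0$ for all $t\ge0$. The function $e$ is quasi-local both as a function of the $X$-row alone and as a function of the $Y$-row alone.*

Consider two models with zero rewards that differ only in row $j$, which is of type $X$ in one and of type $Y$ in the other. Under this coupling, $H^Y(\pi)=H^X(\pi)+e(t_j)-e(t_{j-1})$. Therefore
$$\max_\pi\{H^X(\pi)+e(t_j)\}=\max_\pi\{H^Y(\pi)+e(t_{j-1})\}.$$
Since $\mathbb Ee(0)=0$, we also have $\theta_j^X[e]=\theta_j^Y[0]$ and $\theta^Y_{j-1}[e]=\theta^X_{j-1}[0]$. For $1<j<k$, two applications of Lemma 6.3 give
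$$|\mathbb Ef(\bar G^X)-\mathbb Ef(\bar G^Y)|\le B^C\big(\beta^X_j+\beta^X_{j+1}+\beta^Y_{j-1}+\beta^Y_j\big).$$
For $j=1$ or $j=k$, one application is replaced by the addition of $e(1)$ or $e(T)$. This costs at most $2B\le2Bk/\sqrt m$.

Replace the rows in uniformly random order. Given the model before step $r$, the row to be replaced is uniform among $k-r+1$ rows. Given the model after step $r$, it is uniform among $r$ rows. By Lemma 6.2, the total error is at most $B^Ck/\sqrt m$. Together with (6.4), this completes the comparison.

**Step III.** It remains to compute the constants $\mathsf M$.

**Lemma 6.6.** *Let $\mathsf m(\ell)$ be the expected maximum, over times $0,\dots,\ell$, of a walk with steps distributed as $w_1(1)-w_2(1)$. Then*
$$\mathsf m(\ell)=u_\ell+\rho+O(\ell^{-1/2}),\qquad\rho=\frac1\pi\int_0^\infty\log\frac{1-|\varphi(t)|^2}{t^2}\,\frac{dt}{t^2},$$
*where $u_\ell$ does not depend on the weight law and the integral converges absolutely. For standardized Bernoulli weights, $\rho=-d/2$.*

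For either value of $\iota$, the process $\Gamma_1(s)-\Gamma_1(1)$ is such a walk, and $\mathbb E\Gamma_1(1)=0$. Hence $\mathsf M=\mathbb E\,\mathsf m(hT_2-1)$. The two values of $(k-1)\mathsf M$ thus differ by $k(\rho+d/2)+o(\lambda_n)$. By (6.5), (6.6) and Step II,
$$L(n,k)\approx L^{\rm B}(n,k)+k\big\{\rho+(1-2p)d/2\big\}.$$
Since $(1-2p)d=\kappa$, the last term is $\mathfrak ck$. ∎

#### 6.1.3 Proofs of Theorems 3.1 and 4.1

For Theorem 3.1, pass to a subsequence on which either $k\ge n^{2/5}$ or $k<n^{2/5}$. In the first case, $\lambda_n=n^{1/2}k^{-1/6}$ satisfies (2.2), because $nk^{-5/3}\ge n^{1-5\alpha/3}$ and $k^{1/3}\ge n^{2/15}$. Theorem 2.1 and Lemma 3.1 give the result.

In the second case the argument of Bodineau and Martin (2005) applies. By Lemma 6.8, $L(n,k)$ is within $O_{\mathbb P}(Bk)$ of a Brownian passage time. For small $\varepsilon$ we have $Bk=o(n^{1/2}k^{-1/6})$, and Lemma 6.9 concludes the proof.

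For Theorem 4.1, use Theorem 2.1 with $\lambda_n=k$. By Lemma 3.1, $L^{\rm B}(n,k)-2\sqrt{nk}=o_{\mathbb P}(k)$. ∎

### 6.2 Proofs of the supporting lemmas

#### 6.2.1 Proof of Lemma 6.1

Let $\ell_0=\lceil A(B^2+x/\sqrt m)\rceil$ for a large constant $A$. We may assume $k\ge6\ell_0$. Halve the set of rows repeatedly, as evenly as possible, until all blocks have size in $[\ell_0,3\ell_0)$.

Suppose that the path spends time $u\ge m\ell/4$ in a block of $\ell$ rows. Let it spend times $u_1,u_2$ in the two halves, which have $\ell_1,\ell_2$ rows. Its sum of increments in the block is within $x+2B\ell$ of the optimum between the same endpoints. Thus, on $\Omega_0$,
$$2\sqrt{u_1\ell_1}+2\sqrt{u_2\ell_2}\ge2\sqrt{u\ell}-3B\sqrt u-4B\ell-x .$$
It follows that the unit vectors $(\sqrt{u_a/u})_{a=1,2}$ and $(\sqrt{\ell_a/\ell})_{a=1,2}$ are at distance at most
$$\eta_\ell=\big\{3B/\sqrt\ell+8B/\sqrt m+2x/(\ell\sqrt m)\big\}^{1/2}.$$
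Since $\ell_a\ge\ell/3$, we obtain $\sqrt{u_a/\ell_a}\ge(1-2\eta_\ell)\sqrt{u/\ell}$.

Along any branch the sizes decrease geometrically, and there are $O(\log n)$ of them. So $\sum\eta_\ell\le1/8$ if $A$ is large. Initially $u/\ell\ge m-1$. By induction, every block satisfies $u\ge m\ell/4\ge m$. Any $6\ell_0$ consecutive rows contain a block, and the lemma follows. ∎

#### 6.2.2 Proof of Lemma 6.2

If $k=2$ and $\tau_1=0$, then $D_1=\max_{1\le t\le T}Z_1(t)-Z_1(1)$ and $D_2=\max_{1\le t\le T}Z_1(t)-Z_1(T)$. Lemma 6.10(b) gives the claim.

Now let $k^2\ge m$ and condition on $T$. Up to a factor $2$ and a term $m^{-1/2}$, the supremum defining $\beta_j$ can be restricted to powers of two $x\le2\sqrt m$. It therefore suffices to prove
$$\sum_j\mathbb P(D_j\le x)\le B^Ckx/\sqrt m,\qquad x\ge1.\tag{6.8}$$
Put $J=\lceil C_0B^2\rceil$. As $k\ge\sqrt m$, we may discard the rows outside $J<j\le k-J$.

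*Short segments occur at exceptional points.* Call $(t,j)$, with $t\ge m$, *$y$-critical* if both
$$S[(t,j-1)\to(t+m,j+J)]-S[(t,j+1)\to(t+m,j+J)]\le y,$$
$$S[(t-m,j-J)\to(t,j+1)]-S[(t-m,j-J)\to(t,j-1)]\le y.$$
The two conditions involve disjoint columns. By Lemma 6.10(c) and reversal, a given point is $y$-critical with probability at most $B^Cy^4/m^2$, for $y\ge1$.

Let $R\le m$ be a power of two. We claim that, on $\Omega_0$,
$$t^*_j-t^*_{j-1}<8R,\quad t\in[t^*_{j-1},t^*_j]\quad\Longrightarrow\quad(t,j)\text{ is }B^4\sqrt R\text{-critical}.\tag{6.9}$$
Let $z=(t^*_{j+J},j+J)$. Between $(t^*_{j-1},j-1)$ and $z$, the sum of the increments of $\pi^*$ is within $2B(J+1)$ of the optimum. Comparing the starting points involves three increments over times less than $8R$. Hence
$$S[(t,j-1)\to z]-S[(t,j+1)\to z]\le2B(J+1)+3B\sqrt{8R}\le B^4\sqrt R .$$
The left side is nondecreasing in the time coordinate of $z$. Indeed, take an optimal path from $(t,j-1)$ to the earlier endpoint and one from $(t,j+1)$ to the later endpoint, and replace them by their minimum and maximum as in (6.1). Lemma 6.1 gives $t^*_{j+J}\ge t+m$, so the first condition holds. The second is symmetric.

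Let $\mathcal C_j(R)$ be the event that $[t^*_{j-1},t^*_j]$ contains a multiple $t$ of $R$ for which $(t,j)$ is $2B^4\sqrt R$-critical. We next show that
$$\sum_j\mathbb P(\mathcal C_j(R))\le B^Ck\sqrt{R/m}.\tag{6.10}$$
For $0\le a\le3k$, call the box $(a,j)$ *open* if such a critical point exists with $t\in[am,(a+1)m)$. This has probability at most $\vartheta=B^CR/m$. Boxes in distinct rows of one residue class modulo $2J+1$ are independent.

Within one class, consider chains of $r$ open boxes with $j$ increasing and $a$ nondecreasing. The probability that such a chain exists is at most
$$\binom kr\binom{3k+r}r\vartheta^r\le(4e^2k^2\vartheta/r^2)^r.$$
So the longest chain has expected length at most $4ek\sqrt\vartheta+2$. The rows in which $\mathcal C_j(R)$ holds yield a chain. Summing over the classes and using $k\ge\sqrt m$ proves (6.10).

*Near ties.* By (6.9) and (6.10), rows in which the segment of $\pi^*$ has length less than $4$ contribute at most $B^Ck/\sqrt m$ to (6.8).

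Let $R_*$ be the largest power of two not exceeding $m$. Fix $j$, a power of two $R\le R_*$ and a multiple $t$ of $R$. Define two events.

- $E_t$: we have $D_j\le x$ and $[t-R,t+R]\subset[t^*_{j-1},t^*_j]$. If $R<R_*$, we also require that $t^*_j-t^*_{j-1}<8R$ and that $(t,j)$ is $B^4\sqrt R$-critical.
- $F_t$: every path of deficit at most $8B$ has $t_{j-1}<t<t_j$. If $R<R_*$, we also require that one of these paths has $t_j-t_{j-1}<8R$ and that $(t,j)$ is $2B^4\sqrt R$-critical.

On $\Omega_0$, if $D_j\le x$ and $t^*_j-t^*_{j-1}\ge4$, then some $E_t$ holds for some $R$.

Put $A=\lfloor\sqrt R/(B^3x)\rfloor$. If $A=0$ and $R=R_*$, then (6.8) is trivial. If $A=0$ and $R<R_*$, then $\bigcup_tE_t\subset\mathcal C_j(R)$, and (6.10) bounds the contribution of this $R$ as required. For $A\ge1$ we shall prove
$$\mathbb P(E_t)\le4A^{-1}\mathbb P(F_t)+O(n^{-10}).\tag{6.11}$$

This suffices. If $R<R_*$, at most nine of the $F_t$ hold simultaneously, and each implies $\mathcal C_j(R)$. If $R=R_*$, at most $T/R_*+k\le7k$ pairs $(j,t)$ satisfy $F_t$. In both cases $\sum_{j,t}\mathbb P(E_t)\le B^Ckx/\sqrt m$, and we sum over the $O(\log n)$ values of $R$.

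To prove (6.11), take an independent copy of each cell $\omega_j(s)$ with $s\in(t-R,t+R]$, and independent uniform variables $U_s$ on the unit interval. For $0\le a\le A$, put $u_a=aB^2x/R$, so that $u_a\le1/(B\sqrt R)$. Define $\omega^a$ by substituting the copy whenever $U_s\le u_a$ and the copy has the larger increment.

Relative to the original law, a resampled cell with increment $y$ has density $1+u_ag(y)$, where $g(y)=\mathbb P(X_j<y)-\mathbb P(X_j>y)$. Here $|g|\le1$ and $\mathbb Eg(X_j)=0$. By Hoeffding's inequality, the likelihood ratio of $\omega^a$ lies between $1/2$ and $2$ outside a set that is rare under both laws.

The moment bounds imply that a copy raises an increment by at least $c$ with probability at least $c$. By binomial tail bounds, the following statements hold outside a rare event.

- Each step from $a$ to $a+1$ adds at least $x+17B$ to the total increment of each of $(t-R,t]$ and $(t,t+R]$.
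- The total addition over all steps is at most $2B\sqrt R$.
- All rewards in all the $\omega^a$ are bounded by $B$.

Suppose that these statements hold, that $\omega^a\in E_t$, and that $b>a$. The optimal path of $\omega^a$ collects all further additions. The rewards of any path change by at most $4B$ in total, since only two turns touch row $j$. So this path has deficit at most $8B$ in $\omega^b$.

A path that violates $t_{j-1}<t<t_j$ misses one of the two halves. Its deficit in $\omega^b$ is therefore at least $x+9B$. The differences defining criticality change by at most $2B\sqrt R$. Consequently $\omega^b\in F_t\setminus E_t$, and
$$\sum_{a<A}\mathbf 1\{\omega^a\in E_t\}\le\mathbf 1\{\omega^A\in F_t\}.$$
Taking expectations and using the bounds on the likelihood ratios gives (6.11). ∎

#### 6.2.3 Proof of Lemma 6.3

Write $Z=Z_i$ and $\beta=\beta_i+\beta_{i+1}$. Since $\tau_i=0$, the time $t_i^*$ is the first maximizer of $Z$ on $[t^*_{i-1},t^*_{i+1}]$.

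Call $s\in[t^*_{i-1},t^*_i]$ a *left record* if $Z(s)>Z(s')$ for all $s'\in[t^*_{i-1},s)$. Call $s\in[t^*_i,t^*_{i+1}]$ a *right record* if $Z(s)\ge Z(s')$ for all $s'\in(s,t^*_{i+1}]$. Enumerate the records as
$$\dots<a_2<a_1<a_0=t_i^*=b_0<b_1<b_2<\cdots .$$
When $a_\nu$ and $b_\nu$ exist, let $\mathsf w_\nu$ be the pair of strings of columns indexed by $(a_\nu,a_0]$ and $(b_0,b_\nu]$. It determines $\mathsf w_{\nu'}$ for $\nu'\le\nu$.

Let $Q_\nu$ be the law of an independent pair $\mathsf w=(\mathsf w^-,\mathsf w^+)$ constructed as follows. For $\mathsf w^-$, draw i.i.d. columns until the $\nu$-th strict ascending ladder epoch of the walk with steps $X_i-X_{i+1}$. For $\mathsf w^+$, draw i.i.d. columns until the $\nu$-th weak ascending ladder epoch of the walk with steps $X_{i+1}-X_i$, and reverse their order.

Put $\nu_0=\lceil B^2\rceil$. Call an environment *$\nu$-regular* if $a_\nu$ and $b_\nu$ exist, if
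$$a_{\nu_0}-a_\nu\ge\nu^2/B^3,\qquad b_\nu-b_{\nu_0}\ge\nu^2/B^3,\tag{6.12}$$
and if every function $e$ with $|e|\le B$ satisfies
$$G[e]-G=\max_{a_{\nu_0}\le s\le b_{\nu_0}}\{Z(s)-Z(a_0)+e(s)\}.\tag{6.13}$$

**Lemma 6.7** (Insertion). *Let $2\nu_0\le\nu\le\sqrt m$. The environment is $\nu$-regular with probability at least $1-B^C\nu\beta$. Moreover, suppose that $|\psi|\le1$, that $\psi$ is $m^{-1/2}$-Lipschitz, and that $|F|\le1$. Then*
$$\big|\mathbb E[\psi(G)F(\mathsf w_\nu)]-\mathbb E\psi(G)\,Q_\nu(F)\big|\le B^C\nu\beta,$$
*where $F(\mathsf w_\nu)=0$ if $\mathsf w_\nu$ is undefined.*

*Proof.* Regard the environment $\omega$ as a string of $T$ columns. If $\mathsf P$ is the law of one column, then $\omega$ has law
$$\mathbb P=m^{-1}\sum_{N\le T<N+m}\mathsf P^{\otimes T}.$$
Draw $\mathsf w\sim Q_\nu$ independently. Let its two strings have lengths $\ell^-$ and $\ell^+$, and put $\ell=\ell^-+\ell^+$. Form $\omega'$ by inserting $\mathsf w^-\mathsf w^+$ after column $t=t_i^*$. Primed quantities refer to $\omega'$.

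*The good event.* Let $\mathcal G$ be the event on which the following three conditions hold.

1. We have $\omega\in\Omega_0$, $\ell\le m/B^3$, $T+\ell<N+m$, and $D_i\wedge D_{i+1}>B^4\sqrt\ell$.
2. In the inserted columns, all rewards are bounded by $B$, and every sum of $r$ consecutive increments in a row is bounded by $B\sqrt r$.
3. In each inserted string, the $\nu_0$ ladder heights nearest the junction of $\mathsf w^-$ and $\mathsf w^+$ sum to more than $2B$, and the other heights sum to at least $c\nu$.

By Lemma 6.10(b), the length $\ell_1$ of one ladder excursion satisfies $\mathbb P(\ell_1>r)\le CB/\sqrt r$ for $r\le m$. Since $\beta\ge m^{-1/2}$, integration gives $\mathbb E(1\wedge\beta\sqrt{\ell_1})\le B^2\beta$. By subadditivity,
$$\mathbb E(1\wedge\beta\sqrt\ell)\le2B^2\nu\beta.\tag{6.14}$$

Given $\mathsf w$, condition 1 fails with probability at most $B^C\beta\sqrt\ell$. On $\{\ell\le m\}$, failure of condition 2 is rare, because the strings are initial pieces of i.i.d. sequences. Failure of condition 3 is rare, because the ladder heights are i.i.d. and exceed $c$ with probability at least $c$. Hence $\mathbb P(\mathcal G^c)\le B^C\nu\beta$.

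*The optimal path after insertion.* Work on $\mathcal G$. A path $\pi'$ in $\omega'$ gives a path $\pi$ in $\omega$ when the times $[t,t+\ell]$ are collapsed to $t$. Call $\pi'$ *aligned* if $t'_{i-1}<t$ and $t'_{i+1}>t+\ell$. For an aligned path,
$$H'(\pi')=H(\pi)+S^{\mathsf w}_{i+1}(\ell)+Z^{\mathsf w}(u),\qquad u=\{(t'_i-t)\vee0\}\wedge\ell,\tag{6.15}$$
where $S^{\mathsf w}$ and $Z^{\mathsf w}$ are the walks formed from the inserted columns. The first maximizer of $Z^{\mathsf w}$ is $\ell^-$.

Since $D_i,D_{i+1}>0$, the path $\pi^*$ lifts to an aligned path with $t'_i=t+\ell^-$. By (6.15), this lift is the smallest maximizer among aligned paths. Its weight is within $2B\sqrt\ell$ of $G$.

If $\pi'$ is not aligned, then $t_{i-1}\ge t$ or $t_{i+1}\le t$. So $\pi$ has deficit $x\ge D_i\wedge D_{i+1}>B^4\sqrt\ell$. Suppose that $\pi'$ has $r$ turns in the inserted columns. They all collapse to time $t$, so Lemma 6.1 gives $r\le C_0(B^2+x/\sqrt m)+1$. Using $\ell\le m/B^3$, we find
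$$H'(\pi')\le G-x+3(r+1)B\sqrt\ell\le G-x/2+CB^3\sqrt\ell\le G-B^4\sqrt\ell/3 .$$
Thus paths that are not aligned have deficit greater than $2B$ in $\omega'$. The lift of $\pi^*$ is the smallest maximizer in $\omega'$, and $|G'-G|\le2B\sqrt\ell$.

In $\omega'$, the time $t$ is a left record and $t+\ell$ is a right record. The records between them are exactly the inserted ladder epochs. Therefore
$$a'_\nu=t,\qquad a'_0=t+\ell^-,\qquad b'_\nu=t+\ell,\qquad \mathsf w_\nu(\omega')=\mathsf w.\tag{6.16}$$
Conditions 2 and 3 give (6.12). By condition 3 and (6.15), a path of deficit at most $2B$ is aligned and has $t'_i\in[a'_{\nu_0},b'_{\nu_0}]$. With (6.15), this gives (6.13). So $\omega'$ is $\nu$-regular.

*The law after insertion.* Partition $\mathcal G$ according to the values of $(T,t,\ell^-,\ell^+)$. Ladder epochs are stopping times. Hence, on each part, the law of $(\omega,\mathsf w)$ is a restriction of $m^{-1}\mathsf P^{\otimes(T+\ell)}$, and insertion only permutes the columns. Since $T+\ell\in[N,N+m)$, the image measure of each part is a restriction of $\mathbb P$.

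By (6.16), the environment $\omega'$ determines $(T,t,\ell^-,\ell^+)$, so the images of different parts are disjoint. The law of $\omega'$ on $\mathcal G$ is therefore dominated by $\mathbb P$, and its mass is at least $1-B^C\nu\beta$. This proves the first assertion, and also gives
$$\mathbb E[\psi(G)F(\mathsf w_\nu)]=\mathbb E[\psi(G')F(\mathsf w);\mathcal G]+O(B^C\nu\beta).$$
On $\mathcal G$ we have $|\psi(G')-\psi(G)|\le2\wedge2B\sqrt{\ell/m}$. The second assertion follows from (6.14) and the independence of $G$ and $\mathsf w$. ∎

We return to Lemma 6.3. Put $\Delta=G[e]-G$. Since $|\Delta|\le\max_t|e(t)|$ and $\mathbb E\max_te(t)^2\le Cn^2$, rare events contribute $O(n^{-4})$ to the expectations below. We may thus assume (6.2).

Let $\nu_l=2^l\nu_0$, and let $l_*$ be the largest $l$ with $\nu_l\le\sqrt m$. For $1\le l\le l_*$, let $M_l$ be the largest power of two not exceeding $\nu_l^2/B^3$. If $\mathsf w_{\nu_l}$ exists and (6.12) holds with $\nu=\nu_l$, put
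$$F_l=\max_{a_{\nu_0}\le s\le b_{\nu_0}}\{Z(s)-Z(a_0)+e_{M_l}(s)\}.$$
Otherwise put $F_l=0$, and set $F_0=0$.

If $\mathsf w_{\nu_l}$ exists, let $d_l$ be $F_l-F_{l-1}$ clipped to the real interval $[-B^4/\nu_l,B^4/\nu_l]$. Otherwise put $d_l=0$. By (6.12), $d_l$ is a function of $\mathsf w_{\nu_l}$ and of $V'=t_i^*+V\bmod\Lambda$. The variable $V'$ is uniform and independent of the environment.

In a $\nu_l$-regular environment, (6.2) and (6.13) give $|\Delta-F_l|\le2B^3/\nu_l$. For $l=0$ this bound always holds. Let $\bar l$ be the first level $l\ge1$ at which regularity fails, with $\bar l=l_*+1$ if there is none. No clipping occurs below level $\bar l$, so
$$\Big|\Delta-\sum_{l=1}^{l_*}d_l\Big|\le CB^4/\nu_{\bar l}.$$
By Lemma 6.7, $\mathbb P(\bar l=l)\le B^C\nu_l\beta$ for $l\le l_*$. The right side therefore has expectation at most $B^C\beta$.

Apply the second part of Lemma 6.7 to each $\nu_ld_l/B^4$, conditionally on $V'$, and sum over $l$. For $\psi$ as in that lemma, we obtain
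$$\big|\mathbb E[\psi(G)\Delta]-c_*\,\mathbb E\psi(G)\big|\le B^C\beta,\qquad c_*=\sum_l\mathbb E_{V'}Q_{\nu_l}(d_l).\tag{6.17}$$

The constant $c_*$ involves only rows $i$ and $i+1$. Apply (6.17) with $\psi=1$ to the model formed by these two rows, with $N=2m$. By Lemma 6.2,
$$|\bar\theta-c_*|\le B^C/\sqrt m,\qquad\bar\theta:=\theta_i[e]-\theta_i[0].$$
Finally, take $\psi=f'(\cdot-\theta_i[0])$. Taylor's formula gives
$$\mathbb Ef(G[e]-\theta_i[e])-\mathbb Ef(G-\theta_i[0])=\mathbb E[\psi(G)(\Delta-\bar\theta)]+O(B^2/\sqrt m).$$
By (6.17), the right side is at most $B^C\beta$ in absolute value. ∎

#### 6.2.4 Proof of Lemma 6.4

A normalized sum of $h_0=q+1$ weights has more than $q$ points in its support. So its Hankel matrix of moments up to order $2q$ is positive definite. This remains true after formal deconvolution by $N(0,\varsigma^2)$, if $\varsigma$ is small. Gaussian quadrature then provides a finitely supported law with the first $q$ deconvolved moments. This constructs $\tilde w$.

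Let $X$ and $\tilde X$ be steps of the two walks. The convolution of an indicator with $N(0,\varsigma^2/2)$ has derivatives of each order bounded independently of the set. Lindeberg replacement of the $h/h_0$ summands therefore gives
$$d_{\rm TV}\big(X+N(0,\varsigma^2/2),\ \tilde X+N(0,\varsigma^2/2)\big)\le Ch^{-(q-1)/2}\le Cn^{-3}.$$

Now replace the steps of the walk one at a time, starting with the last. Let $U$ be step $t$, which is being replaced. Let $\xi'$ be the $N(0,\varsigma^2)$ component of step $t+1$, or an auxiliary variable if $t=\ell$. The noisy walk is a function of $(U+\xi(t),U+\xi')$ and of independent variables. This pair is in turn a function of $U+(\xi(t)+\xi')/2$ and the independent variable $\xi(t)-\xi'$. So each replacement costs at most $Cn^{-3}$. ∎

#### 6.2.5 Proof of Lemma 6.5

Let $S$ denote either of the walks $S^X$ and $S^Y$. Let $\mathsf Q_M(u\,|\,x)$ be the $u$-quantile of $S(M)-x/2$ given $S(2M)=x$. Fix a large constant $A$ and put $\eta=h^{-1/4}$. We claim that
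$$\begin{aligned}|\mathsf Q^X_M(u|x)-\mathsf Q^Y_M(u|x)|&\le\eta M^{-1/2},\\ |\mathsf Q_M(u|x)-\mathsf Q_M(u|y)|&\le\eta M^{-1/2}|x-y|+n^{-2},\end{aligned}\tag{6.18}$$
whenever $M\le2\Lambda$, $n^{-12}\le u\le1-n^{-12}$ and $|x|,|y|\le A\sqrt{M\log n}$. We also claim the first bound for the unconditional quantiles of $S(M)$.

The variable $S(M)/\sqrt M$ is a normalized sum of $K=Mh/h_0\ge cn^\varepsilon$ copies of $\tilde w$. Its density $f_K$ has an Edgeworth expansion of every order, with uniform remainder (Feller, 1971, Section XVI.2, Theorem 2). Fix $A'$ and take the order large enough. For $|z|\le A'\sqrt{\log n}$,
$$f_K(z)=(2\pi)^{-1/2}e^{-z^2/2}\,\Pi(z)\,\{1+O(n^{-3})\},$$
where $\Pi$ is a polynomial with $\Pi=1+o(1)$ and $|\Pi'|\le(\log n)^CK^{-1/2}$ on this range. Because three moments match, $|\Pi^X-\Pi^Y|\le(\log n)^CK^{-1}$ there.

The conditional density of $(S(M)-x/2)/\sqrt M$ is proportional to $f_K(a+z)f_K(a-z)$, where $a=x/(2\sqrt M)$. Its normalizing constant is at least $cn^{-A^2/4}$. The densities $f_K$ are uniformly bounded and have uniformly sub-Gaussian tail probabilities. So the conditional mass outside $|z|\le A''\sqrt{\log n}$ is at most $n^{-20}$ for large $A''$. We take $A'=A+A''$.

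Inside this range, each conditional density is $(1+o(1))\pi^{-1/2}e^{-z^2}$. The ratio of the two densities being compared in (6.18) is $1+O(\delta)$, where respectively
$$\delta=(\log n)^CK^{-1}+n^{-3}\quad\text{and}\quad\delta=(\log n)^C(KM)^{-1/2}|x-y|+n^{-3}.$$
At the $u$-quantile, the distribution functions thus differ by $O(\delta\{u\wedge(1-u)\})$. Within distance $(\log n)^{-1/2}$ of that quantile, the densities are at least $c\{u\wedge(1-u)\}$. Hence the quantiles differ by $O(\delta)$. Multiplying by $\sqrt M$ proves (6.18). The unconditional case is proved in the same way.

Construct both walks on $[0,2\Lambda]$ from the same independent uniform variables. First generate $S(2\Lambda)$ by its quantile function. Then, for each dyadic interval $I=[a,a+2M]$, set
$$S(a+M)=\tfrac12\{S(a)+S(a+2M)\}+\mathsf Q_M\big(U_I\,\big|\,S(a+2M)-S(a)\big).$$
Outside a rare event, all the uniform variables lie in the range of (6.18). Outside another, all increments over dyadic intervals of length $2M$ are at most $\frac A2\sqrt{M\log n}$ in absolute value.

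Let $\delta_M$ be the maximum of $|S^Y-S^X|$ over multiples of $M$. By (6.18),
$$\delta_M\le(1+2\eta M^{-1/2})\,\delta_{2M}+\eta M^{-1/2}+n^{-2}.$$
It follows that $\delta_M\le M^{-1/2}$ for all $M$.

On a dyadic interval $I$ of length $M$, rerun the $Y$-recursion with the same uniform variables, but starting from the endpoint values of $S^X$. Call the result $\hat S$. By induction over the levels and the second bound in (6.18), $\max_I|\hat S-S^Y|\le CM^{-1/2}$.

All the densities are positive, so the uniform variables used inside $I$ are functions of the $X$-increments in $I$. Hence $\hat S-S^X$ is a function of these increments, and it approximates $S^Y-S^X$ within $CM^{-1/2}$. The same holds with $X$ and $Y$ interchanged.

Finally, take $V$ independent, read both rows starting from time $V$, and put $e(t)=(S^Y-S^X)(t+V)$. Each row is i.i.d. and independent of $V$, and $e$ has the stated properties. ∎

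#### 6.2.6 Proof of Lemma 6.6

Let $Z$ be the walk, and put $g=|\varphi|^2$. By the formula of Kac (1954),
$$\mathsf m(\ell)=\sum_{j\le\ell}\frac{\mathbb EZ(j)^+}j=\sum_{j\le\ell}\frac1{\pi j}\int_0^\infty\frac{1-g(t)^j}{t^2}\,dt .$$
We claim that $\int_0^\infty|g^j-e^{-jt^2}|\,t^{-2}dt\le Cj^{-1/2}$. For $t\le t_0$ with $t_0$ small, this follows from $|g^j-e^{-jt^2}|\le Cjt^4e^{-jt^2/2}$.

For larger $t$, note that $g^j$ is nonnegative and positive definite. Its integral against a translate of a triangular kernel is therefore largest for the centered kernel. So its integral over any real interval of length $t_0$ is at most $Cj^{-1/2}$, and the claim follows.

By Fubini's theorem,
$$\mathsf m(\ell)=\sum_{j\le\ell}(\pi j)^{-1/2}+\frac1\pi\int_0^\infty\log\frac{1-g(t)}{1-e^{-t^2}}\,\frac{dt}{t^2}+O(\ell^{-1/2}),$$
with absolute convergence. The middle term differs from $\rho$ by an absolutely convergent integral that does not involve $g$.

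For Bernoulli weights, $1-g(t)=4d^{-2}\sin^2(dt/2)$. Use the product $\sin v/v=\prod_{r\ge1}\cos(v/2^r)$ and the identity
$$\int_0^\infty\frac{\log\cos^2v}{v^2}\,dv=\int_0^{\pi/2}\frac{\log\cos^2v}{\sin^2v}\,dv=-\pi .$$
They give $\rho=-d/2$. ∎

#### 6.2.7 Proof of Lemma 3.1

We use the notation of Lemma 6.11. Put
$$x_c=p(n-k)+2\sqrt{p(1-p)nk},\qquad z_c=1+\delta,\qquad\delta=\frac{(1+r)\sqrt k}{\sqrt{nr}-r\sqrt k}.$$
Let $s=k^{1/3}/\delta\sim\sqrt{p(1-p)}\,n^{1/2}k^{-1/6}$, and let
$$\Psi(z)=\log\Phi(z)-x_c\log z=n\log(1+rz)+k\log(z-1)-(x_c+k)\log z .$$
Direct calculation gives $\Psi'(z_c)=\Psi''(z_c)=0$ and $\Psi'''(z_c)\sim2s^3$. Also $\Psi^{(4)}=O(k\delta^{-4})$ on $|z-z_c|\le\delta/2$. Hence
$$\Psi(z_c+\zeta/s)-\Psi(z_c)\to\zeta^3/3\tag{6.19}$$
locally uniformly, together with derivatives. Let $y=x_c+s\xi$ be an integer, with $\xi$ bounded below.

For $A(y)$, integrate over $z=z_0e^{\mathrm i\vartheta}$ with $z_0=z_c+1/s$. On this circle,
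$$\frac{d\,\mathrm{Re}\,\Psi}{d\cos\vartheta}=\frac{nrz_0}{|1+rz|^2}-\frac{kz_0}{|z-1|^2}.$$
This is smallest at $\vartheta=0$, where it equals $z_0^2\Psi''(z_0)+z_0\Psi'(z_0)\sim2s^2$. Thus $\mathrm{Re}\,\Psi(z)\le\Psi(z_0)-s^2(1-\cos\vartheta)$.

For $\tilde A(y)$, integrate over $z=1+\delta'e^{\mathrm i\vartheta}$ with $\delta'=\delta-1/s$. Here
$$-\frac{d\,\mathrm{Re}\,\Psi}{d\cos\vartheta}=\frac{\delta'}{|z|^2}\Big\{x_c+k-\frac{nr(1+r)}{|r+1/z|^2}\Big\}.$$
At $\vartheta=0$ this is asymptotic to $2(\delta s)^2$, by (6.19). Both factors are smallest there. Thus $-\mathrm{Re}\,\Psi(z)\le-\Psi(1+\delta')-(\delta s)^2(1-\cos\vartheta)$. For negative $\xi$, the extra factor $|z/z_c|^{s\xi}\le Ce^{C\delta s(1-\cos\vartheta)}$ is absorbed, because $\delta s=k^{1/3}\to\infty$.

After the rescaling in (6.19), the two contours tend to the lines $\mathrm{Re}\,\zeta=\pm1$. The bounds above permit dominated convergence, which gives
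$$s\,z_c^{y}\,\Phi(z_c)^{-1}A(y)\to\mathrm{Ai}(\xi),\qquad s\,z_c^{-y}\,\Phi(z_c)\,\tilde A(y)\to\mathrm{Ai}(\xi),$$
locally uniformly. Both left sides are bounded by $Ce^{-\xi/2}$ in absolute value.

Conjugation by powers of $z_c$ does not change the determinant in Lemma 6.11. The conjugated and rescaled kernel converges to the Airy kernel and is bounded by $Ce^{-(\xi+\xi')/2}$. Hadamard's inequality then yields $\mathbb P(\mathcal L(n,k)\le x_c+s\xi)\to F_2(\xi)$. ∎

### 6.3 Auxiliary lemmas

The first lemma is the strong approximation theorem of Sakhanenko (1985).

**Lemma 6.8.** *Let $S$ be a walk with i.i.d. steps $X$ of mean $0$ and variance $1$, and let $q>2$. For each $\ell$ there is a coupling with a standard Brownian motion $W$ such that $\mathbb E\max_{t\le\ell}|S(t)-W(t)|^q\le C_q\,\ell\,\mathbb E|X|^q$. The constant $C_q$ depends only on $q$.*

The next lemma combines Baryshnikov (2001) with Tracy and Widom (1994). The GUE is normalized so that every entry has second absolute moment $1$. We write $W[\,\cdot\to\cdot\,]$ for passage times through independent Brownian motions, with real turning times.

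**Lemma 6.9.** *The vector $(W[(0,1)\to(1,j)])_{j\le\ell}$ has the law of $(\chi_j)_{j\le\ell}$, where $\chi_j$ is the largest eigenvalue of the leading $j\times j$ submatrix of a GUE matrix. Moreover, $\ell^{1/6}(\chi_\ell-2\sqrt\ell)\Rightarrow F_2$ as $\ell\to\infty$.*

**Lemma 6.10.** *The following hold in every model.*

*(a) The complement of $\Omega_0$ is rare.*

*(b) For $x\ge0$ and $\ell\le8n$, we have $\mathbb P(\max_{1\le t\le\ell}\pm Z_j(t)\le x)\le C(x+B)/\sqrt\ell$.*

*(c) For $y\ge1$ and $1\le\ell\le B^3$,*
$$\mathbb P\big(S[(0,a)\to(m,a+\ell+1)]-S[(0,a)\to(m,a+\ell-1)]\le y\big)\le B^Cy^2/m .$$

*Proof.* Apply Lemma 6.8 to each row, with $q$ large. Outside a rare event, $|S_j(\lceil t\rceil)-W_j(t)|\le B/2$ for all $j$ and all real $t\le8n$. Discrete and Brownian passage times through $\ell$ rows then differ by at most $B\ell$.

By Lemma 6.9, the median of $\chi_\ell$ is $2\sqrt\ell+O(1)$. Gaussian concentration and a union bound give the last condition in $\Omega_0$. The other two follow from the inequalities of Markov and Rosenthal. This proves (a). Part (b) follows from the coupling and the reflection principle.

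For (c), let $\mathsf H$ be a GUE matrix of size $\ell+2$. Let $v$ be a unit top eigenvector of its leading $\ell\times\ell$ submatrix, padded with zeros. The last two coordinates $\zeta$ of $\mathsf Hv$ are independent standard complex Gaussians, so $\mathbb P(|\zeta|^2\le u)\le u^2/2$. Since $\chi_{\ell+2}I-\mathsf H$ is positive semidefinite,
$$|\zeta|^2\le|(\chi_{\ell+2}I-\mathsf H)v|^2\le2\|\mathsf H\|(\chi_{\ell+2}-\chi_\ell).$$
The event $\|\mathsf H\|>B^2$ is rare. Hence $\mathbb P(\chi_{\ell+2}-\chi_\ell\le u)\le2B^4u^2+O(n^{-10})$. Take $u=\{y+2B(\ell+2)\}/\sqrt m$ and use the coupling. ∎

Finally, put $r=p/(1-p)$. By the dual Robinson–Schensted–Knuth correspondence, $\mathcal L(n,k)$ is distributed as the first part of a partition $\lambda$ with law proportional to $s_\lambda(1^k)s_{\lambda'}(r^n)$ (Johansson, 2001; Gravner, Tracy and Widom, 2001). The formula of Okounkov (2001) for Schur measures gives the following.

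**Lemma 6.11.** *Let $\Phi(z)=(1+rz)^n(1-1/z)^k$, and put*
$$A(y)=\frac1{2\pi\mathrm i}\oint\Phi(z)z^{-y-1}dz,\qquad\tilde A(y)=\frac1{2\pi\mathrm i}\oint\frac{z^{y-1}}{\Phi(z)}\,dz.$$
*The first contour encircles $0$. The second encircles $1$ but not $-1/r$. For integers $x\ge0$,*
$$\mathbb P(\mathcal L(n,k)\le x)=\det(I-K)_{\ell^2\{x,x+1,\dots\}},\qquad K(a,b)=\sum_{l\ge1}A(a+l)\tilde A(b+l).$$

The cited formula applies directly when $r<1$. Since $A(y)=0$ for $y>n$, both sides are rational in $r$. The identity therefore holds for all $r>0$.
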